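# Positive solutions of two equations with five monomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the maximal number of non-degenerate positive solutions of two real polynomial equations in two variables with five monomials in total. The answer is eight. The best previous example has seven solutions, and the bound of Bihan and Sottile is fifteen. Our upper bound comes from a signed count of tangent lines along the fold of the Gale dual map, which we control through a real rational function of degree three. The systems with eight solutions are obtained by unfolding a multiple root.

## 1 Introduction

A *five-term system* is a system of equations
$$\sum_{i=1}^5 c_{1i}\,x^{a_i}=\sum_{i=1}^5 c_{2i}\,x^{a_i}=0$$
in $x=(x_1,x_2)$, with coefficients $c_{ji}\in\mathbf R$ and exponent vectors $a_1,\dots,a_5\in\mathbf R^2$. A solution is *positive* if $x_1,x_2>0$, and *non-degenerate* if the Jacobian determinant does not vanish there.

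More generally, let $X(n,k)$ be the maximal number of non-degenerate positive solutions of $n$ equations in $n$ variables with $n+k+1$ monomials in total. Descartes' rule gives $X(1,k)=k+1$, and Bihan [Bih07] proved $X(n,1)=n+1$. The first open case is $X(2,2)$, the case of five-term systems. We show that $X(2,2)=8$.

**Theorem 1.1 (Upper bound).** *A five-term system has at most eight non-degenerate positive solutions.*

**Theorem 1.2 (Sharpness).** *There are positive integers $d,p,r$ and real numbers $c_0,c_1,c_2$ such that the system*
$$x^py^r=c_0+c_1x^d+c_2y^d,\qquad x^ry^p=c_0+c_2x^d+c_1y^d$$
*has eight non-degenerate positive solutions.*

Both statements improve on the known bounds. Khovanskii's theorem [Kho91] gives $X(2,2)\le 5184$, and Bihan and Sottile [BS07] lowered this to $15$. Bihan's recent multivariate rule of signs gives at most $11$ for most combinatorial types of systems, and at most $13$ outside one exceptional family [Bih26, Remark 11.7]. In the other direction, Haas [Haa02] found two trinomials with five positive solutions, which is optimal for trinomials by Li, Rojas and Wang [LRW03]. El Hilany [EH18] constructed a five-term system with seven solutions by tropical methods.

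The proof of Theorem 1.1 rests on one inequality. By Gale duality, the positive solutions correspond to the zeros of a proper map $F$ from an open polygon $\Delta$ to $\mathbf R^2$. The critical points of $F$ lie on a conic, which carries five distinguished complex points, the *cusps*. Let $\mathfrak a$ be the number of open arcs of the conic in $\Delta$, and let $\mathfrak c$ be the number of cusps in $\Delta$. Let $\mathfrak l$ be the maximal number of disjoint cusp-free subarcs along which the image of $dF$ turns by more than $\pi$. Precise definitions are in Section 2.

**Theorem 1.3 (Fold inequality).** *For a generic five-term system,*
$$|F^{-1}(0)|\le 1+\mathfrak a+\mathfrak c+2\mathfrak l .$$

**Remark 1.4.** The map $F$ is the one studied in [BS07]. There, one component of $F$ is singled out and the Khovanskii–Rolle theorem is applied along its zero set. We work with the argument of $F$ instead, which treats all directions at once and retains the signs that Rolle's theorem discards.

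The paper is organized as follows. Section 2 attaches a cubic rational function to a five-term system. Section 3 proves Theorem 1.3, and Section 4 gives restrictions on the position of the cusps. In Section 5 we combine these to obtain $\mathfrak a+\mathfrak c+2\mathfrak l\le7$. Section 6 constructs the systems with eight solutions, independently of the rest, and concludes the proofs.

Several of our tools have a history. Real dessins of rational functions were used for sharp fewnomial bounds in [Bih07, BE17], and cusps of discriminant curves appear in [DRRS07, FNR17]. The signed count of Section 3 belongs to the family of global formulas for maps between surfaces found in [Hae60, Qui78]. Describing five lines as tangents to a conic is classical, and is applied to amoebas in [Nis26]. Our example is symmetric in the two variables, like that of Haas, and we unfold it by successive perturbations in the manner of Bautin [Bau52].

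## 2 Cubic rational functions for five-term systems

We fix distinct real numbers $t_1,\dots,t_5$ and set $W(t)=\prod_i(t-t_i)$. Polynomials of degree at most $2$, $3$ or $5$ are regarded as binary forms of that degree, so they may have zeros at $\infty$. Lagrange interpolation shows, for $0\le j\le 2$, that
$$\sum_i \frac{\eta_i\,t_i^k}{W'(t_i)}=0\ \text{ for }0\le k\le j\iff \eta_i=g(t_i)\text{ for some $g$ with }\deg g\le 3-j. \tag{1}$$

### 2.1 Gale duality

Let $\mathbf{RP}^2$ be the plane of non-zero real quadratics $q$ up to scale. The five lines $q(t_i)=0$ cut it into convex *chambers*, and no three of these lines meet. The *pentagon* is the chamber in which all $q(t_i)$ have the same sign. Any other chamber consists of the quadratics with one root in $I$ and one in $I'$, for two distinct components $I,I'$ of $\mathbf{RP}^1\setminus\{t_1,\dots,t_5\}$.

**Definition 2.1.** A *Gale map* is a map
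$$F:\Delta\to\mathbf R^2,\qquad F(q)=\sum_i b_i\log|q(t_i)|-u,$$
where $\Delta$ is a chamber, $u,b_i\in\mathbf R^2$ and $\sum b_i=0$. We define a pair of cubics $v=(P,Q)$ and a rational function $\lambda$ by
$$\sum_i\frac{b_i}{t-t_i}=\frac{v(t)}{W(t)},\qquad \lambda=\frac PQ .$$
The Gale map is *generic* if

(a) $\lambda$ has degree $3$ and only simple critical points,

(b) the $\lambda(t_i)$ are five distinct regular values of $\lambda$,

(c) $0$ is a regular value of $F$.

**Proposition 2.2.** *If a five-term system has at least $m$ non-degenerate positive solutions, then some generic Gale map has at least $m$ zeros.*

*Proof.* This is Gale duality [BS07] in suitable coordinates. Any $m$ non-degenerate solutions survive small changes of the coefficients and exponents. We may therefore assume that the $a_i$ affinely span $\mathbf R^2$, and that the columns of $(c_{ji})$ are $\kappa_i(1,t_i)$ with $\kappa_i\neq0$ and distinct $t_i$.

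Let the $b_i$ be the columns of a matrix whose rows form a basis of the affine relations among the $a_i$. Then $x\mapsto[x^{a_1}:\dots:x^{a_5}]$ is a bijection from $\mathbf R_{>0}^2$ to the set of positive points $[y]$ with $\sum b_i\log y_i=0$. By (1), the equations $\sum_i c_{ji}y_i=0$ hold if and only if $\kappa_iW'(t_i)y_i=q(t_i)$ for a quadratic $q$. So the positive solutions correspond to the zeros of a Gale map with $u=\sum b_i\log|\kappa_iW'(t_i)|$.

Moving the $a_i$ moves the pencil spanned by $P,Q$ through an open set, so we can achieve (a) and (b). Moving the $\kappa_i$ then moves $u$ through an open set, and Sard's theorem gives (c). ∎

From now on $F$ is a generic Gale map. The vectors $b_i=v(t_i)/W'(t_i)$ are pairwise linearly independent by (b). At most two of the $q(t_i)$ vanish at a boundary point of $\Delta$, so $F$ is proper.

**Remark 2.3.** If $x,x'$ are the roots of $q$, then
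$$dF=\frac{v(x)\,dx}{W(x)}+\frac{v(x')\,dx'}{W(x')}. \tag{2}$$
We are free to apply a real Möbius transformation to $t$ that keeps the $t_i$ finite. We may also apply a linear automorphism to the target of $F$, which changes $\lambda$ by a real Möbius transformation.

### 2.2 The fold

Consider the Bézoutian
$$q_z(t)=\frac{P(t)Q(z)-P(z)Q(t)}{t-z}=q_t(z).$$
The roots of $q_z$ are the two other points of the fibre of $\lambda$ through $z$. Since $P$ and $Q$ are coprime, the Bézoutian is non-degenerate. Hence $z\mapsto q_z$ parametrizes a smooth conic.

**Lemma 2.4.** *The differential $dF$ has rank one at the points $q_z\in\Delta$, with image spanned by $v(z)$, and rank two elsewhere. The Jacobian of $F$ vanishes simply along the conic.*

*Proof.* Let $\xi$ be a non-zero covector and put $f=\xi\cdot v$. The derivative of $\xi\cdot F$ at $q$ in the direction $\dot q$ is
$$\sum_i \frac{f(t_i)}{q(t_i)}\,\frac{\dot q(t_i)}{W'(t_i)}.$$
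By (1), it vanishes for all $\dot q$ exactly when $f$ is the product of $q$ and a linear form. If $z$ is the zero of that form, this says that $\xi\cdot v(z)=0$ and that $q$ is proportional to $q_z$. This proves the first claim.

The form $dF_1\wedge dF_2$ extends to $\mathbf{CP}^2$ with at most simple poles along the five lines. Its zero divisor therefore has degree at most $5-3=2$, which gives the second claim. ∎

By the lemma and the coprimality of $P,Q$,
$$\sum_i b_i\,d\log q_z(t_i)=\frac{E(z)\,v(z)}{\prod_i q_z(t_i)}\,dz \tag{3}$$
for a real binary form $E$. Comparing degrees shows that $E$ is a quintic. By (b), the denominator has ten distinct zeros, which we call the *poles*. The residue at a pole is one of the $b_i$, so $E$ does not vanish there. Thus the zeros of $E$ are the zeros of the form (3), and they do not depend on the coordinates.

**Definition 2.5.** The five zeros of $E$ in $\mathbf{CP}^1$, counted with multiplicity, are the *cusps*. The *fold* is
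$$\Sigma=\{z\in\mathbf{RP}^1: q_z\in\Delta\},$$
which we identify with its image in $\Delta$. It is either the whole circle or a union of open arcs ending at poles. We write $\mathfrak a$ for the number of these arcs, with $\mathfrak a=0$ for the circle, and $\mathfrak c$ for the number of cusps in $\Sigma$.

Let $\tau(z)$ be the angle of the line $\mathbf Rv(z)$, continued along arcs. An open subarc of $\Sigma$ is *long* if it contains no cusp and the limits of $\tau$ at its two ends differ by more than $\pi$. We write $\mathfrak l$ for the maximal number of disjoint long arcs.

The numbers $\mathfrak a,\mathfrak c,\mathfrak l$ are unaffected by the changes in Remark 2.3.

## 3 The fold inequality

In this section we express the number of zeros of $F$ as a signed count along $\Sigma$, and then estimate that count.

We identify both the target of $F$ and an affine chart containing $\Delta$ with $\mathbf C$. We orient $\Sigma$ as the boundary of the region where the Jacobian is positive. On $\Sigma$ we have $F\ne0$, and we put
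$$\alpha=\arg F,\qquad \delta=\alpha-\tau .$$
Near an end $z_0$ of an arc, $F(q_z)$ is $b_i\log|z-z_0|$ plus an analytic function, and $v(z_0)$ is parallel to $b_i$. Hence $\delta$ tends to a multiple of $\pi$ there. For each component $K$ of $\Sigma$ we therefore obtain an integer
$$N(K)=\frac1\pi\int_K d\delta .$$
It is a signed count of the tangent lines of $F(K)$ through the origin, in which each end contributes $\pm\frac12$.

**Proposition 3.1.** *We have $|F^{-1}(0)|=1+\sum_K N(K)$.*

*Proof.* Away from $F^{-1}(0)$, the critical points of $|F|$ lie on $\Sigma$. Near the ends of $\Sigma$, the derivative of $|F|$ along $\Sigma$ is non-zero. So for large $R$ the set $M=\{|F|\le R\}$ is a compact surface and a deformation retract of $\Delta$, hence a disc. Its boundary meets each end of $\Sigma$ once, transversally.

Let $M_+$ and $M_-$ be the parts of $M$ where the Jacobian $|\partial F|^2-|\bar\partial F|^2$ is non-negative and non-positive, respectively. Put
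$$f_+=\partial F/F\ \text{ on }M_+,\qquad f_-=\overline{\bar\partial F/F}\ \text{ on }M_- .$$
These functions have no zeros, because $dF$ never vanishes. They have winding number $-1$ around each zero of $F$.

On $\Sigma$, the differential $dF$ is $e^{i\tau}$ times a real form, so $\partial F\cdot\bar\partial F$ has argument $2\tau$. Thus $\arg f_+-\arg f_-=-2\delta$ there. Adding the argument principles for $M_+$ and $M_-$ gives
$$-2\pi|F^{-1}(0)|=-2\int_{\Sigma\cap M}d\delta+\sum_\pm\int_{\partial M\cap M_\pm}d\arg f_\pm . \tag{4}$$

Let $\nu\in\mathbf C$ be the outer unit normal of $\partial M$, and write $\log F=r+i\alpha$. Denote normal and tangential derivatives by the subscripts $\nu$ and $T$. Then $r_\nu>0$ and $r_T=0$, the Jacobian has the sign of $\alpha_T$, and
$$2\nu f_\pm=r_\nu\pm\alpha_T\pm i\alpha_\nu .$$
Hence $\nu f_\pm$ has positive real part on $\partial M\cap M_\pm$.

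At a point of $\Sigma\cap\partial M$, the principal arguments of $\nu f_\pm$ are $\pm\psi$, where $|\psi|<\pi/2$ and $\psi\equiv-\delta \pmod\pi$. So $\psi\to0$ as $R\to\infty$. Since $\nu$ makes one full turn, the last sum in (4) tends to $-2\pi$. This proves the formula. ∎

**Lemma 3.2.** *Suppose that a component $K$ of $\Sigma$ contains $c$ cusps and at most $l$ disjoint long arcs. Then $N(K)\le 1+c+2l$ if $K$ is an arc, and $N(K)\le c+2l$ if $K$ is the circle.*

*Proof.* Assume $N=N(K)>0$. Along $K$, write $F'=\rho\,e^{i\tau}$ with $\rho$ real. The zeros of $\rho$ are the cusps, with their multiplicities, and
$$\alpha'=-\rho\sin\delta/|F| .$$
For $N$ consecutive integers $j$ there are successive disjoint open subarcs $K_j$ on which $\delta$ passes from $j\pi$ to $(j+1)\pi$ while staying strictly between these values.

Call $j$ *good* if $\alpha'>0$ at some point of $K_j$. At such a point $\rho$ has sign $(-1)^{j+1}$. Choose one such point for each good $j$. If $j$ and $j+1$ are both good, then $\rho$ has a zero of odd order between the two chosen points.

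If $j$ is not good, then $\rho$ does not change sign on $K_j$, and $\alpha$ strictly decreases. So $\tau=\alpha-\delta$ decreases by more than $\pi$. Hence $K_j$ is either long or contains a zero of $\rho$ of even order.

Let $b$ be the number of indices that are not good. There are at least $N-1-2b$ good consecutive pairs, and the zeros of even order contribute at least $2(b-l)$ to $c$. Therefore $c\ge N-1-2l$.

On the circle, start at a point where $\delta\in\pi\mathbf Z$ and continue the construction periodically. There are then $N$ consecutive pairs per period, and we get $c\ge N-2l$. ∎

*Proof of Theorem 1.3.* Sum Lemma 3.2 over the components of $\Sigma$ and apply Proposition 3.1. ∎

## 4 Location of the cusps

Long arcs count twice in Theorem 1.3. In two configurations we will need finer information about the cusps in order to control them. We begin with a formula for $E$.

On quadratics $g=g_0+g_1t+g_2t^2$ we use the pairing
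$$\langle g,h\rangle=g_0h_2-\tfrac12g_1h_1+g_2h_0,\qquad\text{so that}\qquad \langle (t-x)^2,h\rangle=h(x).$$
Let $g^*$ be the unique quadratic with $\langle g^*,q_z\rangle=g(z)$ for all $z$. Since $P,Q$ are coprime, there are unique quadratics $g,h$ with $W=Pg+Qh$.

**Proposition 4.1.** *We have $E=-\operatorname{Res}(P,Q)^2\,(Pg^*+Qh^*)$.*

*Proof.* Neither side changes if we apply a matrix of determinant one to $(P,Q)$. To compare the two sides at a general point $x_3$, we may thus assume $Q=(t-x_1)(t-x_2)(t-x_3)$. Write $P_j,Q'_j,W_j$ for the values at $x_j$, and put $V_j=W_jQ_j'/P_j^2$.

When the fibre moves, $ds=Q_j'\,dx_j/P_j$ is independent of $j$. By (2), the first component of (3) equals $(V_1^{-1}+V_2^{-1})\,ds$. We also have
$$\prod_iq_{x_3}(t_i)=-P_3^5W_1W_2,\qquad Q_1'Q_2'=-(x_1-x_2)^2Q_3'.$$
It follows that
$$E(x_3)=(P_1P_2P_3)^2\,P_3\,\frac{V_1+V_2}{(x_1-x_2)^2}.$$

On the other hand, $q_{x_j}(x_k)$ is $-P_jQ_j'$ for $j=k$ and zero otherwise, and $g(x_j)=W_j/P_j$. Hence
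$$g^*=-\sum_j\frac{V_j}{(Q_j')^2}(t-x_j)^2,\qquad g^*(x_3)=-\frac{V_1+V_2}{(x_1-x_2)^2}.$$
Since $Q(x_3)=0$ and $P_1P_2P_3=\pm\operatorname{Res}(P,Q)$, the two sides agree. ∎

**Lemma 4.2.** *Suppose that*
$$\lambda=-\frac At+Bt+\frac C{1-t}\quad(A,B,C>0),\qquad 0<t_1<t_2=1<t_3<t_4<t_5,$$
*and that at least four cusps lie in $(0,\infty)$. Then all five cusps $z_1\le\dots\le z_5$ lie there, and:*

*(a) $z_1<t_5$;*

*(b) if $z_j<1<z_{j+1}$ with $j\le3$, then $\lambda(z_j)>\lambda(z_{j+1})$.*

*Proof.* Take $Q=t(1-t)$ and $P=-A+(A+C)t+Bt^2-Bt^3$. Then
$$q_z(t)=A(1-t)(1-z)+Ctz+Bt(1-t)z(1-z),$$
and therefore, for every quadratic $g$,
$$g^*=\frac{g(0)}A\,t^2+\frac{g(1)}C\,(1-t)^2+\frac{g_2}B .$$
Put
$$\sigma=\sum t_i,\quad \Pi=\prod t_i,\quad \xi=\Pi/A,\quad\eta=1/B,\quad\omega=-W'(1)/C .$$
Because $1$ is the second root of $W$, we have $\sigma>4$ and $\omega>0$.

Write $-W=Pg+Qh$. The values at $0,1,\infty$ determine $g$. The derivative at $1$ and the coefficient of $t^4$ then determine $h(1)$ and $h_2$:
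$$g=(t-1)(\xi+\eta t),\qquad h(1)/C=\xi+\eta-\omega,\qquad h_2/B=(2-\sigma)\eta-\xi .$$
Hence
$$g^*=\frac\eta B-\frac\xi A\,t^2,\qquad h^*\equiv(3-\sigma)\eta-\omega-2(\xi+\eta-\omega)\,t\pmod{t^2}.$$
By Proposition 4.1, $E$ is proportional to $\sum E_jt^j$, where
$$\begin{aligned}E_0&=-A\eta/B, & E_1&=(A+C)\eta/B-(\sigma-3)\eta-\omega,\\ E_5&=B\xi/A, & E_2&=-\xi+(\sigma-4)\eta+3\omega .\end{aligned}$$
Thus $\prod z_i=(A/B)^3/\Pi$ is positive, so the fifth cusp is positive too. Let $e_3$ be the third elementary symmetric function of the $z_i$. Then
$$\sum_i\frac1{z_i}=-\frac{E_1}{E_0}<1+\frac CA,\qquad e_3=-\frac{E_2}{E_5}<\frac AB. \tag{5}$$

Claim (a) follows from
$$t_5^4>\Pi=\frac{(A/B)^3}{\prod z_i}>\frac{(z_3z_4z_5)^3}{\prod z_i}\ge z_1^4 .$$

For (b), put $x=z_j$ and $y=z_{j+1}$. Since $j\le3$, we have $A/B>e_3>xyz_5\ge xy^2$. The inequality $\lambda(x)\le\lambda(y)$ is equivalent to
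$$\frac CA\le\Big(\frac1x-1\Big)\Big(1-\frac1y\Big)\Big(1+\frac{Bxy}A\Big).$$
The last factor is less than $1+1/y$. So this inequality would give $C/A<1/x-1$, contradicting (5). ∎

The second restriction comes from the non-real part of the dessin $\lambda^{-1}(\mathbf{RP}^1)$. Let $Z\subset\mathbf{RP}^1$ be a closed arc between two consecutive real critical values, and suppose that its interior points have only one real preimage. Then $\lambda^{-1}(Z)$ is the disjoint union of a real arc $Z'$ and a Jordan curve $\Gamma$. The curve $\Gamma$ consists of two conjugate arcs and meets $\mathbf{RP}^1$ in two critical points.

**Lemma 4.3.** *If all $t_i$ lie on the same side of $\Gamma$ as $Z'$, then the interior of $Z'$ contains a cusp.*

*Proof.* Normalize $\lambda$ so that $Z=[-2,2]$, and let $\Omega$ be the other side of $\Gamma$. The map $\lambda:\Omega\to\mathbf{CP}^1\setminus Z$ is proper. It has degree one, since the two arcs of $\Gamma$ together cover each bank of $Z$ once.

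So there is a conformal map $t(\zeta)$ from the unit disc onto $\Omega$, commuting with conjugation, such that $\lambda(t(\zeta))=\zeta+\zeta^{-1}$. It extends locally biholomorphically across the unit circle, because the critical points of $\lambda$ are simple.

The form $Q\,dt/W$ has no pole on $\overline\Omega$. Its only zero there is a simple one at $t(0)$. It therefore equals $\zeta k(\zeta)\,d\zeta$, where $k$ is holomorphic and zero-free on the closed disc, and real on $[-1,1]$.

For $z$ in the interior of $Z'$, the roots of $q_z$ are $t(e^{\pm i\varphi})$ with $0<\varphi<\pi$. By (2), the second component of (3) is
$$-2\operatorname{Im}\big(e^{2i\varphi}k(e^{i\varphi})\big)\,d\varphi .$$
The argument of $e^{2i\varphi}k(e^{i\varphi})$ starts at a multiple of $\pi$ and changes by $2\pi$. So this component vanishes for some $\varphi\in(0,\pi)$. As $Q\neq0$ on $Z'$, the corresponding point is a zero of $E$. ∎

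## 5 Upper bounds

The goal of this section is the following estimate.

**Proposition 5.1.** *Every generic Gale map satisfies $\mathfrak a+\mathfrak c+2\mathfrak l\le7$.*

Since $\mathfrak c\le5$, the estimate holds whenever $\mathfrak a\le2$ and $\mathfrak l=0$. Either $\lambda:\mathbf{RP}^1\to\mathbf{RP}^1$ is a threefold covering, or some regular value has only one real preimage. We treat the two cases separately.

### 5.1 The case of a threefold covering

Here $\tau$ identifies $\mathbf{RP}^1$ with $\mathbf R/3\pi\mathbf Z$, and the roots of $q_z$ are $z+\pi$ and $z+2\pi$.

**Lemma 5.2.** *If $\lambda$ is a threefold covering, then $\mathfrak a+\mathfrak c+2\mathfrak l\le7$.*

*Proof.* Suppose first that $\Delta$ is given by two distinct intervals $I,I'$. Then $\Sigma$ is the union of $(I-\pi)\cap(I'-2\pi)$ and $(I'-\pi)\cap(I-2\pi)$. Each of these sets is connected, since $|I|+|I'|<3\pi$. Neither contains both $z$ and $z+\pi$, since then $z+2\pi\in I\cap I'$. So $\mathfrak a\le2$ and $\mathfrak l=0$.

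Now let $\Delta$ be the pentagon. Then $z\in\Sigma$ means that $z+\pi$ and $z+2\pi$ lie in the same component $I$ of the complement of the $t_i$. A component with $|I|>\pi$ gives an arc of length $|I|-\pi$. If $|I|>2\pi$, it also gives an arc of length $|I|-2\pi$. Hence $\mathfrak a\le2$, and $\mathfrak l=0$ unless some $|I|$ exceeds $2\pi$.

In the remaining case we may take $I=(\kappa,3\pi)$, with all $t_i$ in $[0,\kappa]$ and $\kappa<\pi$. The two arcs are
$$\Sigma_1=(\kappa-\pi,\pi),\qquad \Sigma_2=(\kappa+\pi,2\pi),$$
so $\mathfrak l\le1$. It suffices to show that $\mathfrak l=1$ implies $\mathfrak c\le3$.

On $I$ we can write $v\,dt/W=\varrho(\tau)e^{i\tau}d\tau$, with $\varrho$ real and of constant sign. By (2), along $\Sigma_2$ we have
$$dF=\big(\varrho(z-\pi)+\varrho(z+\pi)\big)e^{i(z-\pi)}dz\neq0 .$$
So $\Sigma_2$ contains no cusp.

Assume that $\Sigma_1$ contains a long arc $L$ and at least four cusps. Having length more than $\pi$, the arc $L$ contains $[0,\kappa]$. After reversing the orientation if necessary, at most two cusps of $\Sigma_1$ precede $L$. Number the $t_i$ in increasing order along $L$.

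Choose the coordinate $t$ in which the points $t_2-\pi,\ t_2,\ t_2+\pi$ become $0,1,\infty$. Normalize $\lambda$ to be increasing with poles at these points. After subtracting a constant, it has the form required in Lemma 4.2, and $\Sigma_1\subset(0,\infty)$.

So all five cusps are positive, and the number $j$ of those preceding $L$ is at most $3$. Part (a) of the lemma gives $j\ge1$. The cusps $z_j<1<z_{j+1}$ enclose $L$, so their angles $\tau$ differ by more than $\pi$. This means $\lambda(z_j)<\lambda(z_{j+1})$, which contradicts part (b). ∎

### 5.2 The case of a fibre with one real point

We choose coordinates in which this fibre is $\lambda^{-1}(\infty)$ and its real point is $\infty$. We may then take $P$ monic of degree $3$ and $Q$ positive definite of degree $2$. Thus $\lambda:\mathbf R\to\mathbf R$ runs from $-\infty$ to $+\infty$. In particular, *every long arc contains $\infty$*, so $\mathfrak l\le1$.

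An interval of $\mathbf R$ between two consecutive points of a regular fibre contains exactly one critical point. Otherwise $\lambda$ would take some value four times.

Order the points so that $t_1<\dots<t_5$, and put
$$J_i=\{z\in\mathbf R: q_z(t_i)<0\},\qquad S(z)=\{i: z\in J_i\}.$$
The set $S(z)$ lists the $t_i$ between the roots of $q_z$, so it consists of consecutive integers. By the symmetry of the Bézoutian, $J_i$ is the open interval between the two other points of the fibre through $t_i$. It is empty if those points are not real.

**Lemma 5.3.** *If $J_i\neq\emptyset$ and its two endpoints lie in the same intervals $J_k$, then $J_i$ contains a cusp.*

*Proof.* Take the residue of the second component of (3) at an endpoint $z$. This gives
$$E(z)Q(z)=\frac{Q(t_i)}{W'(t_i)}\;\partial_zq_z(t_i)\prod_{k\ne i}q_z(t_k).$$
The derivative has opposite signs at the two endpoints, while $Q(z)$ and the product keep their signs. ∎

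**Lemma 5.4.** *If $\Delta$ is not the pentagon, then $\mathfrak l=0$ and $\mathfrak a+\mathfrak c\le7$.*

*Proof.* We have $\infty\notin\Sigma$, so $\mathfrak l=0$. There is a proper non-empty subset $S=\{j,\dots,k\}$ of $\{1,\dots,5\}$ such that, away from the poles, $z\in\Sigma$ exactly when $S(z)$ is $S$ or its complement.

Suppose that the complement also consists of consecutive integers. We may then take $j=1$, and
$$\Sigma=\Big(\bigcap_{i\le k}J_i\setminus\overline{J_{k+1}}\Big)\cup\Big(\bigcap_{i>k}J_i\setminus\overline{J_k}\Big).$$
Each part has at most two components. If the first has two, then $J_{k+1}\subset J_k$ and the second is empty. The same holds with the parts exchanged. So $\mathfrak a\le2$.

Otherwise $1<j\le k<5$, and $\Sigma$ is the interval $\bigcap_{i\in S}J_i$ with $\overline{J_{j-1}}$ and $\overline{J_{k+1}}$ removed. So $\mathfrak a\le3$. If $\mathfrak a=3$, then $J_{j-1}$ is a gap between two arcs of $\Sigma$. It contains a cusp by Lemma 5.3, and hence $\mathfrak c\le4$. ∎

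**Lemma 5.5.** *If $\Delta$ is the pentagon, then $\mathfrak a+\mathfrak c+2\mathfrak l\le7$.*

*Proof.* Put $U=\bigcup J_i$ and $V=\bigcap J_i$, so that $\Sigma=(\mathbf{RP}^1\setminus\overline U)\cup V$.

Each non-empty $J_i$ contains a critical point of $\lambda$. The intervals $J_i$ that contain a given critical point and no other are nested. So a component of $U$ with only one critical point equals some $J_i$, and it contains a cusp by Lemma 5.3. Let $\mu$ be the number of the remaining components. There are only four critical points, so $\mu\le2$.

If $V=\emptyset$, then $U$ has $\mathfrak a$ components, and at least $\mathfrak a-\mu$ cusps lie outside $\Sigma$. Thus
$$\mathfrak a+\mathfrak c\le5+\mu. \tag{6}$$
If $V\ne\emptyset$, then $U$ is connected and $\mathfrak a=2$. This settles the case $\mathfrak l=0$.

Now let $L$ be a long arc. By (6), it suffices to prove $\mu=0$ and $V=\emptyset$. The complement of $L$ is an interval $[x,x']$ containing $U$. Since $\tau$ changes by more than $\pi$ along $L$, we have $\lambda(x)>\lambda(x')$. A regular value $s$ between these two values has preimages
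$$y_1<x<y_2<x'<y_3 .$$
As $y_1,y_3\notin\overline U$, no $t_i$ lies in $[y_2,y_3]$ or in $[y_1,y_2]$. Therefore $y_2\notin\overline U$. So each component of $U$ lies in $(y_1,y_2)$ or in $(y_2,y_3)$, and contains only one critical point. This proves $\mu=0$.

Suppose that $V\ne\emptyset$. Then $U$ is connected. Replacing $(t,\lambda)$ by $(-t,-\lambda)$ if necessary, we may assume $U\subset(y_2,y_3)$. Let $s_0<s$ be the minimum of $\lambda$ on this interval. Each value in $[s_0,s)$ is taken twice there, counted with multiplicity. The third preimages form an interval $[y_0,y_1)$ which is free of critical points and contains all the $t_i$.

Values slightly below $s_0$ have one real preimage. Let $Z$ be the arc that runs downwards from $s_0$ to the next critical value, possibly through $\infty$. Its real preimage arc $Z'$ ends at $y_0$. Since $\Gamma$ meets $\mathbf{RP}^1$ only in critical points, all $t_i$ lie on the same side of $\Gamma$ as $Z'$. By Lemma 4.3, there is a cusp whose fibre has only one real point.

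Every point of $(y_1,y_3)$ has a totally real fibre, so this cusp lies in $L$. This contradicts the definition of a long arc. ∎

Lemmas 5.2, 5.4 and 5.5 together prove Proposition 5.1.

## 6 Systems with eight solutions

### 6.1 A symmetric family

Fix $\beta=\sqrt{7/8}$. For parameters $(k_0,k_1,n)$ near $(\frac14,\frac34,16)$, define exponents $\mu,\nu$ by $\mu+\nu=1-1/n$ and $\mu-\nu=\beta$. Both are positive, because $\beta<15/16$. Consider the five-term system
$$\begin{aligned}x^\mu y^\nu&=k_0+k_1\frac{x+y}2+\beta\,\frac{x-y}2,\\ x^\nu y^\mu&=k_0+k_1\frac{x+y}2-\beta\,\frac{x-y}2 .\end{aligned}\tag{7}$$

**Proposition 6.1.** *There are parameters arbitrarily close to $(\frac14,\frac34,16)$ for which (7) has at least eight non-degenerate positive solutions.*

*Proof.* Substituting $x=Re^\theta$ and $y=Re^{-\theta}$ turns (7) into
$$R^{1-1/n}\cosh\beta\theta=k_0+k_1R\cosh\theta,\qquad R^{1-1/n}\sinh\beta\theta=\beta R\sinh\theta. \tag{8}$$

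*Solutions with $\theta\ne0$.* Put $H(\theta)=\beta\sinh\theta/\sinh\beta\theta$. The second equation gives $R=H^{-n}$, and the first becomes
$$\phi(\theta):=k_0H^n+k_1\cosh\theta-H\cosh\beta\theta=0 .$$
Each simple positive zero of the even function $\phi$ yields two non-degenerate solutions.

Write $\phi=\phi_0+\phi_1\theta^2+\phi_2\theta^4+O(\theta^6)$. Modulo $\theta^6$ we have $\log H=\theta^2/48-\theta^4/768$, and
$$\begin{aligned}H^{16}&=1+\tfrac13\theta^2+\tfrac5{144}\theta^4, & \cosh\theta&=1+\tfrac12\theta^2+\tfrac1{24}\theta^4,\\ H\cosh\beta\theta&=1+\tfrac{11}{24}\theta^2+\tfrac{23}{576}\theta^4, & H^{16}\log H&=\tfrac1{48}\theta^2+\tfrac{13}{2304}\theta^4 .\end{aligned}$$
Hence $\phi_0=\phi_1=\phi_2=0$ at $(\frac14,\frac34,16)$. The truncations of $H^{16}$, $\cosh\theta$ and $H^{16}\log H$ are linearly independent. So $(\phi_0,\phi_1,\phi_2)$ are local coordinates on the parameter space at this point.

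At the same point, $\phi(\theta)\to+\infty$ as $\theta\to\infty$, because $16(1-\beta)>1$. Fix $\theta_3>0$ with $\phi(\theta_3)>0$. We make three perturbations, each small enough to preserve the inequalities already obtained.

1. Make $\phi_2<0$, keeping $\phi_0=\phi_1=0$. Then $\phi(\theta_2)<0$ for some $\theta_2\in(0,\theta_3)$.
2. Make $\phi_1>0$, keeping $\phi_0=0$. Then $\phi(\theta_1)>0$ for some $\theta_1\in(0,\theta_2)$.
3. Make $\phi_0<0$.

Now $\phi$ has at least three positive zeros. After a further small change, $k_1$ is a regular value of $(H\cosh\beta\theta-k_0H^n)/\cosh\theta$, and all zeros of $\phi$ are simple. This gives six non-degenerate solutions.

*Solutions with $\theta=0$.* These are the zeros of $R^{1-1/n}-k_0-k_1R$. At the initial parameters, this function is strictly concave, vanishes at $R=1$ with derivative $3/16$, and tends to $-\infty$ as $R\to\infty$. So it has two simple positive zeros, and they survive the perturbations.

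Afterwards neither zero equals $1$, since $k_0+k_1-1=\phi_0\neq0$. The Jacobian matrix of (8) at these two solutions is diagonal. Its first entry is non-zero because the zeros are simple, and its second entry is $\beta(R^{1-1/n}-R)\ne0$. This gives two more non-degenerate solutions. ∎

### 6.2 Proofs of the main theorems

*Proof of Theorem 1.1.* By Theorem 1.3 and Proposition 5.1, a generic Gale map has at most eight zeros. The claim follows from Proposition 2.2. ∎

*Proof of Theorem 1.2.* Take a system given by Proposition 6.1. Eight of its non-degenerate positive solutions persist when $\mu,\nu$ are replaced by sufficiently close positive rational numbers $p/d,r/d$. Substituting $x^d,y^d$ for $x,y$ gives a polynomial system of the stated form. By Theorem 1.1, it has exactly eight non-degenerate positive solutions. ∎
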